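\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\Agree}{\mathrm{Agree}}
\newcommand{\List}{\mathrm{List}}
\newcommand{\Obf}{\mathrm{Obf}}

\title{Properly learning circuits with queries is NP-hard,\\ even weakly and under the uniform distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that properly learning general Boolean circuits with membership queries is NP-hard. The hardness holds under the uniform distribution. It persists if the hypothesis may have $1.1$ times as many gates as the target and need only beat random guessing by $2^{-\delta N}$, where $N$ is the number of variables and $\delta>0$ is a constant. Previous unconditional NP-hardness results for learning circuits used specially designed distributions and did not allow queries.

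The reduction turns a hypergraph into a function that is cheap to compute if the vertices of a small cover are processed first. In the other direction, we show that any small circuit correlated with the function reveals a large independent set through its wiring alone.

The same reduction shows that, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no indistinguishability obfuscator maps single-output circuits of size $s$ to circuits of size $1.1s+\poly(\lambda)$. The previous lower bound (Lu, Mazor, Oliveira and Pass 2024) was $s+\Omega(s/\log s)$ and needed multi-output circuits.
\end{abstract}

\section{Introduction}

Boolean circuits are the most general concept class in learning theory, since every efficiently computable hypothesis can be written as one. Learning them \emph{properly} means observing a function that has a small circuit and producing a circuit of about the same size that approximates it. If $\mathrm{NP}=\mathrm{RP}$, this takes polynomial time: draw a sample and search for a small consistent circuit~\cite{BEHW87}. If one-way functions exist, the task is hard, even for learners that can query the target and may output any efficient hypothesis~\cite{Val84,GGM86}.

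Whether hardness follows from $\mathrm{NP}\ne\mathrm{RP}$ alone is a different question. The answer is known to be yes for learners that receive only random examples and must handle every distribution. To our knowledge it has remained open for learners with membership queries, which are part of Valiant's original model. It has also remained open under the uniform distribution, with or without queries.

\paragraph{This work.} We prove hardness in both settings at once. The \emph{advantage} of $h$ on $f$ is $\Pr_x[h(x)=f(x)]-\frac12$ for uniform $x$.

\begin{theorem}\label{thm:learn}
There is a constant $\delta>0$ with the following property. Suppose a randomized algorithm is given $s\le1.002N$ and queries to a function $f:\zo^N\to\zo$ that has a circuit of size $s$. Suppose it runs in time $\poly(N)$ and, with probability at least $2/3$, outputs a circuit of size at most $1.1s$ with advantage at least $2^{-\delta N}$ on $f$. Then $\mathrm{NP}=\mathrm{RP}$.
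\end{theorem}

The theorem is insensitive to the usual choices of basis. The target uses $\wedge,\vee,\neg$ with every gate counted, while the hypothesis may use all gates of fan-in two.

\subsection{Background and context}

\paragraph{Learning circuits from random examples.}
The study of NP-hardness of proper learning began with Pitt and Valiant~\cite{PV88}. Finding a smallest circuit consistent with a list of examples is NP-hard~\cite{HJLT96,ILO20}. Hirahara~\cite{Hir22} proved hardness with a superconstant gap in size, under randomized reductions. These reductions define the target only on the support of a distribution that encodes the instance, so they cannot answer queries. Goldberg, Juvekar and Kabanets~\cite{GJK26} obtain NP-hardness of improper learning for distributions of full support. They assume subexponentially secure obfuscation and a conjecture in proof complexity. Barriers to unconditional NP-hardness of improper learning appear in~\cite{ABX08}.

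\paragraph{Learning with queries.}
NP-hardness with queries is known for two restricted classes: DNF formulas, by Feldman~\cite{Fel06}, and decision trees, by Koch, Strassle and Tan~\cite{KST23,KST24}. The DNF result needs inverse-polynomial error. The decision tree results allow a small constant error and use a nonuniform distribution.

\subsection{Other related work}

\paragraph{Circuit minimization.}
Ilango, Loff and Oliveira~\cite{ILO20} proved that minimizing multi-output circuits from truth tables is NP-hard under randomized reductions. For a single output the truth-table problem, MCSP, is not known to be NP-hard. When the input is a circuit, Gajulapalli~\cite{Gaj26} recently proved that deciding whether one gate can be saved is $\Sigma_2^p$-complete. That theorem concerns exact equivalence and does not constrain circuits that may err. For monotone circuits, strong hardness of learning holds under the randomized Exponential Time Hypothesis~\cite{CRGS26}.

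\paragraph{The overhead of obfuscation.}
Indistinguishability obfuscation~\cite{BGI12} can be built with polynomial overhead~\cite{JLS21}. Building on Mazor and Pass~\cite{MP24}, Lu, Mazor, Oliveira and Pass~\cite{LMOP24} showed that some overhead is necessary. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, multi-output circuits of size $s$ cannot be obfuscated in size $s+o(s/\log s)$. They also prove lower bounds for single-output circuits that have access to a database.

\subsection{Technical remarks about Theorem~\ref{thm:learn}}

\paragraph{The target can be given explicitly.}
The reduction produces a low-degree polynomial, which is easy to learn improperly by interpolation. All of the difficulty lies in finding a small circuit.

\begin{theorem}\label{thm:gap}
There are a constant $\delta>0$ and a deterministic polynomial-time reduction that maps a CNF formula to a constant-degree polynomial $f$ over $\F_2$ in $N$ variables and a number $s\le1.002N$, such that:
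\begin{itemize}
\item[$\circ$] Yes case: If the formula is satisfiable, then $f$ has a circuit of size at most $s$.
\item[$\circ$] No case: Otherwise, every circuit of size at most $1.1s$ has advantage less than $2^{-\delta N}$ on $f$.
\end{itemize}
\end{theorem}

The advantage is optimal up to the value of $\delta$. By Parseval's identity, some parity or its negation has advantage at least $2^{-N/2-1}$ on $f$, and our instances have $1.1s\ge N$.

\paragraph{Implications for testing.}
Having a circuit of size $s$ can be tested under the uniform distribution with $\poly(s/\varepsilon)$ queries~\cite{DLM07}. By Theorem~\ref{thm:gap}, no tester runs in polynomial time for any fixed $\varepsilon<1/2$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\paragraph{Implications for obfuscation.}
The reduction also rules out obfuscation of rate one.

\begin{theorem}\label{thm:io}
If some indistinguishability obfuscator maps every single-output circuit of size $s$ to a circuit of size at most $1.1s+\poly(\lambda)$, where $\lambda$ is the security parameter, then $\mathrm{NP}\subseteq\mathrm{BPP}$.
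\end{theorem}

This improves the circuit lower bound of~\cite{LMOP24} in two ways. The additive overhead grows from $\Omega(s/\log s)$ to $\Omega(s)$, and one output bit suffices.

\section{Technical overview}

\subsection{Why earlier arguments do not apply}

To answer queries, a reduction must evaluate its target everywhere without solving the NP-hard instance. We use two devices from the decision tree reduction of~\cite{KST23}. The target depends only on the instance, and an optimal vertex cover affects only its complexity. Also, each vertex receives many variables, so that bookkeeping costs become negligible.

The lower bound needs a different argument for circuits. A circuit can share work between unrelated parts of a function. The usual tool for controlling this is gate elimination, which fixes variables one after another. It soon reaches a subcube of exponentially small measure, where an approximating circuit may behave arbitrarily. We instead identify small features of the wiring and prove that each one costs a constant factor in correlation.

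\subsection{Overview of the proof}

\subsubsection{The core reduction}

Each vertex of a hypergraph receives a block of $L$ variables. A block is in one of three states: $0$, $1$ or $*$. A chain of $L$ gates with one extra input bit can answer either ``is the state $0$?'' or ``is the state $1$?'', and the extra bit selects the question. For an edge $e$, the target asks whether the blocks of $e$ are all in state $0$ or all in state $1$.

If we can afford a second chain for one vertex of $e$, we evaluate it first. Its answer tells us which question to put to every block of $e$. A vertex cover $S$ therefore gives a circuit of about $(n+|S|)L$ gates.

\begin{center}
\fbox{\parbox{0.92\textwidth}{
\centerline{\bf The core reduction}
\begin{itemize}
\item[$\circ$] Yes case: A vertex cover of size $n/1000$ gives a circuit of size $1.002nL$.
\item[$\circ$] No case: A circuit of size $1.105nL$ gives an independent set of size $n/100$.
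\end{itemize}}}
\end{center}

\subsubsection{Modules and obstructions}

A circuit with few more gates than variables contains many \emph{modules}. These are sets of at most three variables that receive at most one bit from the rest of the circuit and send back at most one bit. In a circuit that computes the target, every module must lie in a single block and must be told which question to answer. The blocks containing modules then form an independent set. If they contained an edge, the first of that edge's modules would have to receive its question before any of the others had been read.

\subsubsection{Hardness for exponentially small advantage}

We take a hypergraph of bounded degree and let the target be the parity of the answers on a matching chosen by local rules. If there is no large independent set, a small circuit has $\Omega(n)$ far-apart places where the preceding argument finds a contradiction. The circuit may connect these places arbitrarily. Nevertheless, revealing their variables in topological order shows that the losses in correlation multiply.

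\section{Discussion and future work}

We do not know how far the factor $1.1$ can be raised. A deterministic reduction with $s\ge N$ and a factor above $3.1$ would produce explicit functions that beat the $3.1N-o(N)$ lower bound of Li and Yang~\cite{LY22}. Hardness for hypotheses of every polynomial size would show that $\mathrm{MCSP}\in\mathrm{BPP}$ implies $\mathrm{NP}\subseteq\mathrm{BPP}$, by the learning algorithm of~\cite{CIKK16}. Our targets have polynomially many variables, so our results do not give NP-hardness of MCSP.

For obfuscation, a large gap remains between Theorem~\ref{thm:io} and the known constructions. It would be interesting to rule out every constant factor, even with the help of a plausible circuit lower bound assumption.

\section{Preliminaries}

\paragraph{Circuits.}
A \emph{De Morgan circuit} has fan-in-two $\wedge$ and $\vee$ gates and $\neg$ gates. In a \emph{binary circuit}, each gate has two incoming wires, possibly from the same node, and computes an arbitrary function of them. In both cases there is one node per variable, the output is a gate, and the size $|C|$ is the number of gates. The \emph{fan-out} of a node is its number of outgoing wires.

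All our upper bounds are for De Morgan circuits and all our lower bounds are for binary circuits. The results thus also hold when negations are free. In lower bounds we first delete the gates with no path to the output. The output is then the only gate of fan-out zero.

\paragraph{Hypergraphs.}
Throughout, every edge has at least two vertices and every vertex lies in some edge. A \emph{vertex cover} meets every edge, an \emph{independent set} contains no edge, and a \emph{matching} is a set of disjoint edges. Two vertices are adjacent if some edge contains both, and distances refer to this adjacency.

\paragraph{Pairwise independent sets.}
Let $\F$ be a finite field of characteristic two with $|\F|\ge1024$. Fix $T\subseteq\F$ of size $|\F|/1024$. For $\xi\in\F$ and $J\subseteq\F^2$, define
\[
T_\xi=\{(\theta_1,\theta_2)\in\F^2:\theta_1\xi+\theta_2\in T\},
\qquad
\List(J)=\{\xi\in\F:T_\xi\cap J=\varnothing\}.
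\]
Each $T_\xi$ has density $1/1024$. For a finite set $U$, a set $I\subseteq U\times\F^2$ and $u\in U$, let $I_u=\{\theta:(u,\theta)\in I\}$. Call $u$ \emph{heavy} if $I_u$ has density at least $1/200$. Put $\ell=200\cdot1024$.

\begin{fact}\label{fact:list}
If $I$ has density at least $1/100$, then at least $|U|/200$ elements of $U$ are heavy. Every heavy $u$ has $|\List(I_u)|\le\ell$.
\end{fact}

\begin{proof}
The first statement is averaging. For the second, assume the list is nonempty and choose $\theta\in\F^2$ uniformly. The events $\theta\in T_\xi$ are pairwise independent. So the number of $\xi\in\List(I_u)$ with $\theta\in T_\xi$ has mean $|\List(I_u)|/1024$ and variance at most its mean. It is zero whenever $\theta\in I_u$. Chebyshev's inequality gives $1/200\le1024/|\List(I_u)|$.
\end{proof}

\subsection{Hardness of hypergraph vertex cover}

A \emph{label cover} instance is a bipartite graph on $U\cup W$, an alphabet $\Sigma$, and a map $\pi_{uw}:\Sigma\to\Sigma$ for each edge $uw$. A labeling of the vertices satisfies $uw$ if $\pi_{uw}$ sends the label of $u$ to the label of $w$. The \emph{value} is the largest fraction of edges that one labeling satisfies.

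\begin{theorem}[\cite{AS98,ALMSS98,Raz98,Fei98}]\label{thm:lc}
For every $\varepsilon>0$ it is NP-hard, under deterministic many-one reductions, to distinguish label cover instances of value $1$ from instances of value less than $\varepsilon$. This holds for biregular graphs whose degrees and alphabet size are bounded by constants depending only on $\varepsilon$.
\end{theorem}

Gaps like the next one are known~\cite{DGKR05}. We include a short proof, in the style of~\cite{LY94}, because we need bounded degrees.

\begin{lemma}\label{lem:vc}
There are constants $k\ge3$ and $D$ such that, for $n$-vertex hypergraphs with edges of size at most $k$ and degrees at most $D$, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item[$\circ$] Yes case: There is a vertex cover of size at most $n/1000$.
\item[$\circ$] No case: Every independent set has size less than $n/100$.
\end{itemize}
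\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:lc} with $\varepsilon=1/(200\ell)$, and identify $\Sigma$ with a subset of a field $\F$ of constant size as above. The vertex set is $U\times\F^2$.

For $w\in W$, let $\Gamma(w)$ be its set of neighbors and put $V_w=\Gamma(w)\times\F^2$. A tuple of labels $(\xi_u)_{u\in\Gamma(w)}$ is \emph{consistent at $w$} if all $\pi_{uw}(\xi_u)$ are equal. Its \emph{shadow} is $\bigcup_{u\in\Gamma(w)}\{u\}\times T_{\xi_u}$. For each $w$, make an edge of every subset of $V_w$ that has at least two elements and meets the shadow of every tuple consistent at $w$. In particular, $V_w$ is an edge. Edge sizes and degrees are bounded by constants.

If a labeling $(\xi_u)$ satisfies all constraints, then $\bigcup_{u\in U}\{u\}\times T_{\xi_u}$ is a vertex cover of size $n/1024$.

Conversely, let $I$ be independent with $|I|\ge n/100$. Suppose $w$ has a heavy neighbor. Then $I\cap V_w$ has at least two elements and is not an edge. So it misses the shadow of some consistent tuple $(\xi_u)$, and we label $w$ with the common value of $\pi_{uw}(\xi_u)$. Note that $\xi_u\in\List(I_u)\cap\Sigma$ for each $u\in\Gamma(w)$.

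Label each heavy $u$ with a uniformly random element of $\List(I_u)\cap\Sigma$, and label the remaining vertices arbitrarily. By Fact~\ref{fact:list}, each constraint at a heavy vertex is satisfied with probability at least $1/\ell$. By regularity, the value is at least $1/(200\ell)$.
\end{proof}

\section{A reduction from vertex cover to circuit size}\label{sec:core}

\subsection{The target function}

Let $L\ge6000$ be even. For $u\in\zo$ and $y\in\zo^L$, define the \emph{chain}
\[
B(u;y)=y_1\vee\bigl(y_2\wedge\bigl(y_3\vee\cdots(y_L\wedge u)\cdots\bigr)\bigr).
\]
The \emph{neutral value} of position $j$ is $\nu_j=0$ for odd $j$ and $\nu_j=1$ for even $j$. The \emph{state} $\sigma(y)$ is $y_j$ for the least $j$ with $y_j\ne\nu_j$, and is $*$ if there is no such $j$. Thus $B(u;y)$ equals $u$ in state $*$ and equals $\sigma(y)$ otherwise. For $c\in\zo$ we have
\begin{equation}\label{eq:state}
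\sigma(y)=c\iff B(1-c;y)=c,
\qquad\text{and}\qquad
y_1=y_2=c\implies\sigma(y)=c.
\end{equation}

\begin{definition}[The target]
Let $H$ be a hypergraph on $n$ vertices. A \emph{selector} is a map $M$ from $\zo^m$ to matchings of $H$ such that every edge belongs to some $M(z)$. Give each vertex $v$ a \emph{block} $y_v=(y_{v,1},\dots,y_{v,L})$ of variables. For an edge $e$, let $\Agree_e(y)=1$ iff there is $c\in\zo$ with $\sigma(y_v)=c$ for all $v\in e$. The target, on $N=m+nL$ variables, is
\[
f(z,y)=\bigoplus_{e\in M(z)}\Agree_e(y).
\]
The variables $y_{v,j}$ with $j\ge3$ are called \emph{inner}.
\end{definition}

Given a vertex cover $S$, we use two \emph{routing maps}. Neither depends on $L$.
\begin{enumerate}
\item The first takes $z$ and bits $(p_w)_{w\in S}$ and returns a bit $u_v$ for each vertex $v$. If $v\in e\in M(z)$, then $u_v=\neg\bigvee_{w\in e\cap S}p_w$. For other vertices $u_v$ may be anything.
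\item The second takes $z$ and bits $u_v,a_v$ for all $v$, and returns $\bigoplus_{e\in M(z)}\bigwedge_{v\in e}(u_v\oplus a_v)$.
\end{enumerate}

\begin{theorem}[Circuit size of the target]\label{thm:core}
\leavevmode
\begin{itemize}
\item[$\circ$] Yes case: Given a vertex cover $S$ and De Morgan circuits of total size $R$ for its routing maps, one can construct in polynomial time a De Morgan circuit for $f$ of size at most $(n+|S|)L+R$.
\item[$\circ$] No case: Given a binary circuit for $f$ of size at most $1.105nL$, one can find in polynomial time an independent set of size at least $n/100$. The algorithm does not need access to $H$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of the Yes case]
For each $w\in S$, compute $p_w=B(0;y_w)$ with at most $L$ gates. This bit indicates whether $\sigma(y_w)=1$. Apply the first routing map. Compute $a_v=B(u_v;y_v)$ with $L$ gates for each vertex $v$, and apply the second routing map.

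For correctness, fix $e\in M(z)$ and let $c=\bigvee_{w\in e\cap S}p_w$. If the blocks of $e$ share a state in $\zo$, that state is $c$, because $e\cap S\ne\varnothing$. So $\Agree_e(y)=1$ iff $\sigma(y_v)=c$ for all $v\in e$. Each such $v$ has $u_v=1-c$. By~\eqref{eq:state}, $\sigma(y_v)=c$ iff $a_v\ne u_v$.
\end{proof}

\subsection{Small circuits have many modules}

\begin{definition}[Modules]
A \emph{module} of a binary circuit is a set $P$ of variables, together with some gates, of one of three kinds.
\begin{enumerate}
\item One variable of fan-out zero, with no gates.
\item Two variables of fan-out one and a gate that reads both. This is its \emph{exit gate}.
\item Three variables of fan-out one and distinct gates $G_1,G_2,G_3$ that read one of them each. The gates $G_1$ and $G_2$ have fan-out one and feed $G_2$ and $G_3$, respectively. The other input of $G_1$ is the \emph{entry node}, and $G_3$ is the \emph{exit gate}.
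\end{enumerate}
Modules are \emph{disjoint} if they share no variables and no gates.
\end{definition}

On an input $x$, the \emph{entry value} $b$ and \emph{exit value} $c$ of a module are the values of its entry node and exit gate. We take them to be $0$ when the node in question does not exist. Then $c=\phi(b,x_P)$ for a function $\phi$ that we call the \emph{table} of the module. We take $\phi$ to be independent of $b$ for the first two kinds. In all three cases,
\begin{equation}\label{eq:few}
\text{the set }\{\phi(0,\cdot),\phi(1,\cdot)\}\text{ contains at most }|P|-1\text{ nonconstant functions.}
\end{equation}
Fix a topological order of the circuit. Order disjoint modules by their exit gates, placing modules of the first kind at the start in a fixed order.

\begin{fact}\label{fact:order}
Let $P_1<\dots<P_r$ be disjoint modules with entry values $b_j$ and exit values $c_j$. Let $\omega$ be the part of the input outside them. Then $b_j$ is determined by $(\omega,c_1,\dots,c_{j-1})$, and the output is determined by $(\omega,c_1,\dots,c_r)$. In particular, $b_j$ does not depend on the variables of $P_j,\dots,P_r$.
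\end{fact}

\begin{proof}
The only wires leaving a module start at its exit gate. So every node outside the modules can be evaluated from $\omega$ and the exit gates that precede it. The output gate and each entry node either lie outside all the modules or are exit gates. Finally, the entry node of $P_j$ precedes its exit gate.
\end{proof}

Counting fan-outs to find variables with few subfunctions is a classical method, going back at least to Schnorr~\cite{Sch74}. We need many such sets of variables at once.

\begin{lemma}[Counting modules]\label{lem:count}
Given a binary circuit $C$ and a set $Y$ of variables, one can find in polynomial time at least $|Y|-0.9|C|-1$ disjoint modules whose variables lie in $Y$.
\end{lemma}

\begin{proof}
Let $n_0,n_1,n_2$ count the variables in $Y$ of fan-out zero, one, and at least two. Call those of fan-out one \emph{leaves}. Let $t_i$ count the gates that read exactly $i$ leaves, and put $\mu=|C|-|Y|$. Since $n_1=t_1+2t_2$ and $|C|=t_0+t_1+t_2$,
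\begin{equation}\label{eq:t}
t_1=|Y|-n_0-n_2-2t_2,\qquad t_0=\mu+n_0+n_2+t_2.
\end{equation}

Call a gate that reads exactly one leaf a \emph{link}. Join a link $G$ to a link $G'$ if $G$ has fan-out one and feeds $G'$. Each link has only one input that is not a leaf, so the links split into disjoint maximal paths. Let $\rho$ be the number of paths.

The last link of a path is the output, or feeds a gate that reads no leaf, or has fan-out at least two. Let $\rho'$ count the paths whose last link has fan-out at least two. Then $\rho\le1+2t_0+\rho'$. Counting wires at their sources gives $2|C|\ge n_1+2n_2+(|C|-1)+\rho'$, that is,
\begin{equation}\label{eq:wires}
n_2+\rho'\le\mu+n_0+1.
\end{equation}

Cut each path into triples of consecutive links, leaving at most two links over. Each triple is a module of the third kind. By~\eqref{eq:t} and~\eqref{eq:wires}, the number $\tau$ of triples satisfies
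\begin{align*}
3\tau\ \ge\ t_1-2\rho
&\ \ge\ |Y|-4\mu-5n_0-6t_2-5n_2-2\rho'-2\\
&\ \ge\ |Y|-9\mu-10n_0-6t_2-7.
\end{align*}
There are also $n_0$ modules of the first kind and $t_2$ of the second. All these modules are disjoint, and
\[
10(n_0+t_2+\tau)\ge10n_0+6t_2+3\tau\ge10|Y|-9|C|-7.\qedhere
\]
\end{proof}

Apply the lemma to the inner variables. A circuit of size at most $1.105nL$ has at least
\begin{equation}\label{eq:many}
n(L-2)-0.9945\,nL-1\ \ge\ nL/200
\end{equation}
disjoint modules of inner variables, since $L\ge6000$.

\subsection{Obstructions}

In this subsection $C$ is any binary circuit on the variables of $f$. It need not compute $f$. We say that $F$ \emph{factors through} $F'$ if $F'(\xi)=F'(\xi')$ implies $F(\xi)=F(\xi')$.

\begin{definition}[Obstructions]
Let $O$ be a nonempty set of disjoint modules of inner variables. Let $P$ be its first module and $\phi$ the table of $P$. We call $O$ an \emph{obstruction} if there is an assignment $\alpha$ to the variables outside the modules of $O$ with the following property. For each $b\in\zo$, some assignment $\beta_b$ to the other modules of $O$ makes the restriction $f_{\alpha,\beta_b}:\zo^P\to\zo$ fail to factor through $\phi(b,\cdot)$.
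\end{definition}

\begin{fact}\label{fact:exact}
A circuit that computes $f$ has no obstruction.
\end{fact}

\begin{proof}
By Fact~\ref{fact:order}, $\alpha$ determines the entry value $b$ of $P$. By the same fact applied to $P$ alone, $C_{\alpha,\beta_b}$ factors through $\phi(b,\cdot)$. So it differs from $f_{\alpha,\beta_b}$.
\end{proof}

A module is \emph{two-sided} if it has three variables, all in the same block, and their positions include both an odd and an even number.

\begin{lemma}[Obstructions from one module]\label{lem:single}
If $P$ is a module of inner variables that is not two-sided, then $\{P\}$ is an obstruction.
\end{lemma}

\begin{proof}
If a nonconstant Boolean function factors through $\phi(b,\cdot)$, it equals $\phi(b,\cdot)$ or its negation. By~\eqref{eq:few}, it therefore suffices to find $|P|$ restrictions of $f$ to $P$ whose sets of relevant variables are nonempty and distinct. For each $y_{v,i}\in P$, we give a restriction whose relevant variables are exactly the $y_{v,j}\in P$ with $j\le i$.

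Choose an edge $e\ni v$ and a value $z$ with $e\in M(z)$. Let $c=1-\nu_i$. For every $w\ne v$, set $y_{w,1}=y_{w,2}=c$, and fix the other variables of $y_w$ outside $P$ arbitrarily. By~\eqref{eq:state}, all these blocks are in state $c$, whatever the values on $P$. The edge $e$ has a vertex other than $v$, and the other edges of $M(z)$ avoid $v$. So $f$ is now the indicator of $\sigma(y_v)=c$ or its negation. By~\eqref{eq:state} again, $f$ is $B(\nu_i;y_v)$ or its negation.

Let $J=\{j:y_{v,j}\in P\}$, and let $i'$ be the next element of $J$ after $i$, if there is one. Set $y_{v,j}=\nu_j$ for all $j\notin J$, with one exception: if $i'$ exists and has the same parity as $i$, set $y_{v,i+1}=\nu_i$. We claim that the part of the chain after position $i$ now always evaluates to $\nu_i$.
\begin{itemize}
\item[$\circ$] If $i'$ does not exist, all later positions are neutral and pass on the input $\nu_i$.
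\item[$\circ$] If $i'$ has the same parity as $i$, then position $i+1$ is not neutral and forces the value $\nu_i$.
\item[$\circ$] If $i'$ has the opposite parity, then $J=\{i,i'\}$ because $P$ is not two-sided. Position $i'$ either passes on $\nu_i$ or forces the value $1-\nu_{i'}=\nu_i$.
\end{itemize}
The gate at position $i$ therefore outputs $y_{v,i}$. What remains is a read-once $\wedge/\vee$ formula on the $y_{v,j}$ with $j\in J$ and $j\le i$. It depends on all of them.
\end{proof}

\begin{lemma}[Obstructions from an edge]\label{lem:edge}
Let $e$ be an edge, and let $P_v$ for $v\in e$ be disjoint two-sided modules of inner variables, with $P_v$ in the block of $v$. Then $\{P_v:v\in e\}$ is an obstruction.
\end{lemma}

\begin{proof}
Let $\alpha$ choose $z$ with $e\in M(z)$, set the variables of the blocks of $e$ outside the modules to their neutral values, and fix the other blocks arbitrarily. Then $f_\alpha$ is $\Agree_e$ or its negation.

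For each $w\in e$, the state $\sigma(y_w)$ takes all three values as $P_w$ varies. It is $*$ if all three variables are neutral. It is $1$ if only one odd position is not neutral, and $0$ if only one even position is not neutral.

Let $P_v$ be the first module, with table $\phi$. For $c\in\zo$, assign the other modules so that their blocks are all in state $c$. The restriction of $f$ to $P_v$ is then the indicator of $\sigma(y_v)=c$ or its negation. If both restrictions factored through the same $\phi(b,\cdot)$, so would $\sigma(y_v)$. But $\sigma(y_v)$ takes three values and $\phi(b,\cdot)$ takes at most two. So for each $b$, one of the two assignments serves as $\beta_b$.
\end{proof}

\begin{proof}[Proof of the No case of Theorem~\ref{thm:core}]
Find $nL/200$ or more disjoint modules of inner variables, as in~\eqref{eq:many}. By Fact~\ref{fact:exact} and Lemma~\ref{lem:single}, all are two-sided. Output the set $I$ of vertices whose blocks contain one. By Fact~\ref{fact:exact} and Lemma~\ref{lem:edge}, $I$ is independent. A block contains at most $L/3$ of the modules, so $|I|\ge3n/200$.
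\end{proof}

\section{Consequence for obfuscation}

An \emph{indistinguishability obfuscator} is a probabilistic polynomial-time algorithm $\Obf$. Given $1^\lambda$ and a De Morgan circuit $C$, it always outputs a binary circuit equivalent to $C$. Security means the following for every polynomial $q$. If $C_0,C_1$ are equivalent circuits with the same size and the same number of inputs, both at most $q(\lambda)$, then circuits of size $q(\lambda)$ distinguish $\Obf(1^\lambda,C_0)$ from $\Obf(1^\lambda,C_1)$ with advantage at most $\negl(\lambda)$.

We follow the strategy of~\cite{MP24,LMOP24}. A witness can be read from every small circuit for the target, while obfuscation must hide which witness was used. We combine this with the two-witness argument of Feige and Shamir~\cite{FS90}. Our hypergraph has exponentially many edges and is described by a circuit, as in Umans's succinct set cover instances~\cite{Uma99}.

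\subsection{Encoding witnesses as vertex covers}

\begin{theorem}[\cite{GS99}]\label{thm:gs}
Given $t$ distinct points in $\F^2$ and $d\ge1$, one can list all polynomials of degree at most $d$ whose graphs contain more than $\sqrt{dt}$ of the points, deterministically in time $\poly(t,d,|\F|)$.
\end{theorem}

Let $|\F|$ be the least power of two exceeding $40000\,\ell\lambda$. The vertex set is $V=\F\times\F^2$, so $n=O(\lambda^3)$. For $w\in\zo^\lambda$, let $q_w$ be the polynomial of degree less than $\lambda$ whose coefficients are the bits of $w$. Define
\[
S(w)=\bigcup_{\zeta\in\F}\{\zeta\}\times T_{q_w(\zeta)},\qquad\text{so that }|S(w)|=n/1024.
\]

\begin{lemma}\label{lem:decode}
Given $I\subseteq V$ with $|I|\ge n/100$, one can list all $w$ with $S(w)\cap I=\varnothing$ in time $\poly(\lambda)$.
\end{lemma}

\begin{proof}
Collect the points $(\zeta,\xi)$ with $\zeta$ heavy and $\xi\in\List(I_\zeta)$. By Fact~\ref{fact:list} there are at most $\ell|\F|$ of them. If $S(w)$ misses $I$, then the graph of $q_w$ contains at least $|\F|/200>\sqrt{\lambda\ell|\F|}$ of them. Apply Theorem~\ref{thm:gs} and check each candidate.
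\end{proof}

\subsection{Proof of Theorem~\ref{thm:io}}

Assume that $\Obf$ has output size at most $1.1|C|+p(\lambda)$ for a polynomial $p$.

\begin{lemma}\label{lem:invert}
For every polynomial-time function $g$, there is a probabilistic polynomial-time algorithm that, given $1^\lambda$ and $g(w)$ for uniform $w\in\zo^\lambda$, finds a preimage in $\zo^\lambda$ with probability at least $\frac12-\negl(\lambda)$.
\end{lemma}

\begin{proof}
Let $w_0,w_1\in\zo^\lambda$, and let $A$ be the set of $w\in\zo^\lambda$ with $g(w)\in\{g(w_0),g(w_1)\}$. The edges of $H$ are the subsets of $V$ of size at least $n/100$ that meet $S(w)$ for every $w\in A$. The set $V$ is an edge, and each $S(w)$ with $w\in A$ is a vertex cover.

View $z\in\zo^n$ as a subset of $V$. Let $M(z)=\{z\}$ if $z$ is an edge, and $M(z)=\varnothing$ otherwise. By Lemma~\ref{lem:decode}, $M$ is computable in polynomial time from $(g(w_0),g(w_1))$. So the routing maps of $S(w_0)$ and of $S(w_1)$ have efficiently constructible circuits, with a size bound $R=\poly(\lambda)$ that depends only on $\lambda$.

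Choose an even $L\ge6000$, polynomial in $\lambda$, with $nL\ge1000\max\{R,p(\lambda)\}$. The target $f$ depends on $w_0,w_1$ only through their images. For $b\in\zo$, Theorem~\ref{thm:core} constructs a circuit $C_b$ for $f$ from $w_b$ and the two images. We pad it to size exactly $\lfloor1.002nL\rfloor$.

An obfuscation of $C_b$ has size at most $1.1022nL+0.001nL\le1.105nL$. From it, Theorem~\ref{thm:core} finds an independent set $I$ with $|I|\ge n/100$. Since $I$ is not an edge, it misses $S(w)$ for some $w\in A$. Lemma~\ref{lem:decode} then produces a list containing this $w$.

Now choose $w_0,w_1$ independently and uniformly. Let $\gamma_{b,i}$ be the probability that the list obtained from $\Obf(1^\lambda,C_b)$ contains a preimage of $g(w_i)$. We have shown that $\gamma_{0,0}+\gamma_{0,1}\ge1$. Security, applied to each fixed pair $w_0,w_1$, gives $\gamma_{1,0}\ge\gamma_{0,0}-\negl(\lambda)$.

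To invert a given image, choose $i\in\zo$ at random and use the image as $g(w_i)$. Sample $w_{1-i}$, construct and obfuscate $C_{1-i}$, and search the resulting list. This succeeds with probability $(\gamma_{1,0}+\gamma_{0,1})/2\ge\frac12-\negl(\lambda)$.
\end{proof}

The last step is the argument of~\cite{GR07,KMN14}, which we repeat for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:io}]
Let $Z_\kappa$ be a circuit with $\kappa$ inputs and $\kappa$ gates that always outputs $0$. Put $g(r)=\Obf(1^\kappa,Z_\kappa;r)$, where the coin string $r$ is padded so that its length determines $\kappa$.

Given a circuit $\psi$, pad it to $\kappa$ inputs and $\kappa$ gates. Run the inverter of Lemma~\ref{lem:invert} on $\Obf(1^\kappa,\psi)$, and accept if it finds a preimage under $g$. If $\psi$ is satisfiable, no preimage exists, since obfuscation preserves the function. If $\psi$ is unsatisfiable, it is equivalent to $Z_\kappa$, so by security we accept with probability at least $\frac12-\negl(\kappa)$. Thus $\mathrm{coNP}\subseteq\mathrm{RP}$, and hence $\mathrm{NP}\subseteq\mathrm{BPP}$.
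\end{proof}

\section{Hardness for exponentially small advantage}

\subsection{Definition of the local selector}

Let $H$ have edges of size at most $k$ and degrees at most $D$, where $k\ge3$ and $D$ are the constants of Lemma~\ref{lem:vc}. Use one selector variable $z_e$ for each edge, so that $m\le Dn$. Put $e\in M(z)$ iff $z_e=1$ and $z_{e'}=0$ for every other edge $e'$ that meets $e$. Then $M(z)$ is a matching, and every edge can be selected.

The target is the parity, over all edges $e$, of the \emph{terms}
\[
\mathbf 1[e\in M(z)]\cdot\Agree_e(y).
\]
Each term involves at most $k(L+D)$ variables.

For any vertex cover, the routing maps need only a constant number of gates per vertex and per edge. Their total size is thus at most $R=K_0n$, where $K_0$ depends only on $k$ and $D$. Fix an even \emph{constant} $L\ge\max\{6000D,1000K_0\}$. Then $f$ is a polynomial of constant degree, and it can be written down in polynomial time.

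\subsection{Distant obstructions multiply}

For an obstruction $O$, let $V(O)$ be the set of vertices whose blocks contain a variable of one of its modules. Put $\Lambda=k^2D(L+D)$.

\begin{lemma}\label{lem:product}
Let $O_1,\dots,O_r$ be obstructions in $C$ whose modules are all disjoint. Suppose that $|V(O_j)|\le k$ for each $j$, and that the sets $V(O_j)$ are at distance at least $4$ from one another. Then
\[
\bigl|\E_x(-1)^{C(x)\oplus f(x)}\bigr|\le\bigl(1-2^{-\Lambda-2}\bigr)^r.
\]
\end{lemma}

\begin{proof}
Let $f_j$ be the parity of the terms whose edges meet $V(O_j)$, and let $X_j$ be the set of variables in these terms. Then $|X_j|\le\Lambda$. The sets $X_j$ are disjoint: a common block variable would put two of the sets $V(O_j)$ within distance $2$, and a common selector variable would put them within distance $3$.

Let $Q_j\subseteq X_j$ be the set of variables in the modules of $O_j$. We have $f=f_0\oplus f_1\oplus\dots\oplus f_r$, where $f_0$ involves no variable of any $Q_j$. Let $P_j$ be the first module of $O_j$ and $\phi_j$ its table. Number the obstructions so that $P_1<\dots<P_r$.

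On input $x$, let $b_j$ and $c_j$ be the entry and exit values of $P_j$. The \emph{cell} of $j$ is
\[
\{\xi\in\zo^{P_j}:\phi_j(b_j,\xi)=c_j\}.
\]
Call $j$ \emph{blind} if $f_j$ is nonconstant on this cell when the variables outside $P_j$ are fixed as in $x$. Let $Z$ be the number of blind indices.

\paragraph{Each blind index costs a factor $3/4$.}
Condition on $c_1,\dots,c_r$ and on all variables outside $P_1\cup\dots\cup P_r$. By Fact~\ref{fact:order}, this determines $C(x)$, all the $b_j$, and hence all the cells. By the same fact and induction on $j$, an assignment to $P_1,\dots,P_r$ is consistent with the conditioning iff each $x_{P_j}$ lies in its cell. So the $x_{P_j}$ are conditionally independent and uniform on their cells.

The conditioning also determines $f_0$ and the set of blind indices, and it makes each $f_j$ a function of $x_{P_j}$ alone. A nonconstant $\pm1$-valued function on at most eight points has mean at most $3/4$ in absolute value. Therefore
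\begin{equation}\label{eq:blind}
\bigl|\E(-1)^{C\oplus f}\bigr|\le\E\bigl[(3/4)^Z\bigr].
\end{equation}

\paragraph{Many indices are blind.}
Reveal a uniform input in stages: first the variables outside $Q_1\cup\dots\cup Q_r$, then $Q_1$, then $Q_2$, and so on.

No module of $O_j,\dots,O_r$ precedes $P_j$. Applying Fact~\ref{fact:order} to the modules of all the obstructions shows that $b_j$ is known before $Q_j$ is revealed. Whether $j$ is blind depends only on $b_j$ and the values on $X_j$. The set $X_j\setminus Q_j$ is revealed in the first stage, so the blindness of $j$ is decided once $Q_j$ is revealed.

Let $\alpha_j$ be the assignment from the definition of the obstruction $O_j$. Call $j$ \emph{armed} if $x$ agrees with $\alpha_j$ on $X_j\setminus Q_j$. These events are decided in the first stage. They are independent, with probabilities $2^{-|X_j|+|Q_j|}$.

Suppose that $j$ is armed. The function $f\oplus f_j$ does not involve $Q_j$, and $f_j$ involves only $X_j$. So for either value of $b_j$, the definition of an obstruction gives an assignment to $Q_j\setminus P_j$ under which $f_j$ does not factor through $\phi_j(b_j,\cdot)$. That is, $f_j$ is nonconstant on some fiber of $\phi_j(b_j,\cdot)$. Choosing $x_{P_j}$ in that fiber makes $j$ blind. Hence, whatever has been revealed earlier, an armed $j$ is blind with probability at least $2^{-|Q_j|}$.

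Taking expectations over $Q_r,\dots,Q_1$ in turn, and then over the first stage, gives
\[
\E\bigl[(3/4)^Z\bigr]
\le\E\Bigl[\prod_{j\text{ armed}}\bigl(1-2^{-|Q_j|-2}\bigr)\Bigr]
=\prod_{j=1}^r\bigl(1-2^{-|X_j|-2}\bigr).
\]
Together with~\eqref{eq:blind}, this proves the lemma.
\end{proof}

\begin{theorem}[The No case on average]\label{thm:avg}
There is a constant $\delta>0$ such that, given $H$ and a binary circuit of size at most $1.105nL$ with advantage at least $2^{-\delta N}$ on $f$, one can find in polynomial time an independent set of size at least $n/100$.
\end{theorem}

\begin{proof}
Put $K=k(kD)^3$. At most $K$ vertices lie within distance $3$ of any set of at most $k$ vertices. Let $\delta=2^{-\Lambda-2}/(600K(L+D))$.

Start with the modules given by~\eqref{eq:many}, and repeat the following step for as long as possible. Among the remaining modules, find one that is not two-sided, or a two-sided module in each block of some edge. By Lemma~\ref{lem:single} or Lemma~\ref{lem:edge}, this is an obstruction $O$ with $|V(O)|\le k$. Record it, and discard every module that has a variable in a block within distance $3$ of $V(O)$. Each step discards at most $KL$ modules.

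Suppose that $r$ obstructions are recorded. They satisfy the hypotheses of Lemma~\ref{lem:product}. If $r>n/(600K)$, then since $N\le n(L+D)$, the advantage is at most
\[
\tfrac12\exp\bigl(-2^{-\Lambda-2}r\bigr)\le\tfrac12e^{-\delta N}<2^{-\delta N},
\]
a contradiction.

So $r\le n/(600K)$, and at least $nL/200-nL/600=nL/300$ modules remain. Because no further step is possible, they are all two-sided, and the vertices whose blocks contain them form an independent set. Each block contains at most $L/3$ of them, so this set has size at least $n/100$.
\end{proof}

\subsection{Learning consequence: Proofs of Theorems~\ref{thm:learn} and~\ref{thm:gap}}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Map the formula to a hypergraph by Lemma~\ref{lem:vc}. Output the target $f$ for the local selector, together with $s=\lfloor1.002nL\rfloor\le1.002N$.

In the Yes case, Theorem~\ref{thm:core} gives a De Morgan circuit of size at most $1.001nL+K_0n\le1.002nL$. In the No case there is no independent set of size at least $n/100$. Since $1.1s\le1.105nL$, Theorem~\ref{thm:avg} shows that every binary circuit of size at most $1.1s$ has advantage less than $2^{-\delta N}$.
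\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Given a formula, construct $H$, $f$ and $s$ as above. Run the learner up to its time bound, answering each query by evaluating $f$. Uniform random examples, if it asks for them, are generated in the same way. If it outputs a circuit of size at most $1.1s$, run the algorithm of Theorem~\ref{thm:avg} on that circuit. Accept iff the result is an independent set of size at least $n/100$, which we check directly. In particular, we never need to estimate the advantage.

If the formula is unsatisfiable, no such set exists and we reject. If it is satisfiable, $f$ has a circuit of size $s$. The learner then succeeds with probability at least $2/3$, and whenever it does we accept. Hence $\mathrm{SAT}\in\mathrm{RP}$.
\end{proof}

\end{document}
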